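\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\mcD{\mathcal{D}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcT{\mathcal{T}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\LL{\mathbb{L}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\head}[1]{\vspace{0.2cm}\noindent(\textbf{\emph{#1}}).}

\begin{document}
\title{Dirichlet forms on Mandelbrot's fractal percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
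We construct a diffusion on every non-trivial connected component of planar fractal percolation, as a subsequential scaling limit of simple random walks, and we show that the walk dimension exists and exceeds $2$. The results hold for every subdivision number if the retention probability is close to $1$, and for every retention probability above the site percolation threshold if the subdivision number is large.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}
This paper constructs strongly local, regular Dirichlet forms on the connected components of Mandelbrot's fractal percolation, as limits of renormalized energies on cell graphs.

\head{Fractal percolation} Fix an integer $k\geq2$ and $p\in(0,1)$, and write $\square=[0,1)^2$. A \textit{level-$n$ square} is a set $k^{-n}(z+\square)$ with $z\in\ZZ^2$. Each square $Q$ of level at least $1$ carries a variable $\xi_Q\in\{0,1\}$. These variables are independent, and $\PP(\xi_Q=1)=p$. A square \textit{survives} if $\xi_{Q}=1$ for every square $Q$ of level at least $1$ that contains it. Let $F_n$ be the closure of the union of the surviving level-$n$ squares in $\square$. The \textit{fractal percolation set} is
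\[F=\bigcap_{n\geq0}F_n.\]

The model was introduced by Mandelbrot \cite{Ma}. Chayes, Chayes and Durrett \cite{CCD} found a critical value $p_c(k)<1$ below which $F$ is totally disconnected, and from which on $F$ joins opposite sides of the square with positive probability. As $k\to\infty$, the value $p_c(k)$ tends to the threshold $p_s$ of site percolation on $\ZZ^2$ \cite{CC}. The components of $F$ contain H\"older curves \cite{BCJM}, but no rectifiable ones \cite{Ch,BJ}. We ask whether the random walks on the sets $F_n$ have a non-degenerate limit on these components.\vspace{0.2cm}

For Sierpinski carpets, the corresponding question was answered by Barlow and Bass \cite{BB1,BB2} and by Kusuoka and Zhou \cite{KZ}, and uniqueness came two decades after the first construction \cite{BBKT}. Murugan \cite{Mu} has recently proved the underlying Poincar\'e inequality for all exponents on all generalized carpets. In these spaces, neighboring cells are mirror images of each other. Cao and Qiu \cite{CQ1,CQ2} allowed the cells to slide. Their cells are still congruent and symmetric, and each of them contains the whole boundary of its square or cube.

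Among random fractals, Hambly \cite{H} treated random recursive gaskets, which are finitely ramified. Hambly, Kumagai, Kusuoka and Zhou \cite{HKKZ} treated homogeneous random carpets, where all cells of one level follow the same pattern, so that the reflections survive. Miller and Yuan \cite{MY} constructed and characterized the Brownian motion on non-simple conformal loop ensemble gaskets, whose pieces are glued at finitely many points. This led to the scaling limit of the random walk on critical planar percolation \cite{DMMY}.

For fractal percolation one can rely neither on reflections nor on finite ramification. Different cells are independent, and holes of every size fall on their boundaries. The general theory, including the solution of the resistance conjecture \cite{EB}, takes Poincar\'e and capacity estimates as its input, so it does not supply them here. As far as we know, neither a non-degenerate limit of the walks nor a walk dimension has been obtained for any $p<1$. We obtain both in the following two cases.
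\begin{itemize}
\item[(I)] $p_0\in(p_s,1)$ is arbitrary, $k\geq k_0(p_0)$ and $p\in[p_0,1)$.
\item[(II)] $k\geq 2$ is arbitrary and $p\in[p_1(k),1)$.
\end{itemize}
The constants $k_0(p_0)<\infty$ and $p_1(k)<1$ are fixed in Section \ref{sec4}. By (I) and \cite{CC}, the part of $[p_c(k),1)$ that is not covered has length tending to $0$ as $k\to\infty$.

\head{Cell graphs} Let $W_n$ be the graph whose vertices are the centers of the surviving level-$n$ squares in $\square$, two of them being adjacent if the squares share a side. Its components are called \textit{clusters}. Diameters are taken in the maximum norm $|\cdot|_\infty$. For $x,y\in W_n$, let $R_n(x,y)$ be the effective resistance with unit conductances, and let $\Delta_n(x,y)$ be the least diameter of a path in $W_n$ from $x$ to $y$. Both are infinite if there is no such path.

In Section \ref{sec4} we define deterministic numbers $a_n,\pi_n>0$. With them we set
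\[\mu_n(\{x\})=\frac{\deg(x)}{k^{2n}\pi_n}\quad(x\in W_n),\qquad T_n=\frac{k^{2n}\pi_n}{a_n}.\]

\begin{theorem}\label{thm1}
Assume (I) or (II). There are finite exponents $\zeta\geq\log_k(1/p)$ and $d_W>2$ such that $a_n=k^{-\zeta n+o(n)}$ and $T_n=k^{d_Wn+o(n)}$. For each $\alpha\in(0,\zeta)$, there are a constant $\lambda<\infty$ and random variables $Z_n\geq1$, with $\sup_n\EE Z_n<\infty$, such that the following hold for all $n$.

(a). If $x,y$ lie in the same cluster of $W_n$, then
\[Z_n^{-1}|x-y|_\infty^{\lambda}\leq a_nR_n(x,y)\leq Z_n\Delta_n(x,y)^\alpha.\]

(b). For $r\in(0,1]$, let $W_n(r)$ be the union of the clusters of diameter at least $r$. Then $\mu_n(W_n(r))\leq Z_nr^{-\lambda}$, and
\[\mu_n\big(\{y:\Delta_n(x,y)\leq r\}\big)\geq Z_n^{-1}r^4,\quad\forall x\in W_n(r).\]
\end{theorem}

By the commute time identity, the maximal mean hitting time on each macroscopic cluster is therefore of order $T_n$. In this sense $d_W$ is the walk dimension, and the walk is subdiffusive.

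Call a component $K$ of $F$ \textit{non-trivial} if it has more than one point. Almost surely, each such $K$ determines clusters $K_n$ of $W_n$ that converge to $K$ (Lemma \ref{lemma21}). Let $X^{(n)}$ be the simple random walk on $K_n$, with exponential holding times of mean one.

\begin{theorem}\label{thm2}
Assume (I) or (II), and let $\mathcal N\subset\mathbb N$ be infinite. Almost surely, there is a subsequence of $\mathcal N$ along which the following hold for every non-trivial component $K$ of $F$.

(a). There is a resistance form $(\mcE,\mcF)$ on $K$ whose resistance metric $R$ induces the Euclidean topology, such that $a_nR_n(x_n,y_n)\to R(x,y)$ whenever $x_n,y_n\in K_n$ converge to $x,y$. The measures $\mu_n|_{K_n}$ converge weakly to a finite measure $\mu$ with support $K$.

(b). $(\mcE,\mcF)$ is a conservative, strongly local, regular Dirichlet form on $L^2(K,\mu)$. Its diffusion $X$ hits points and has a jointly continuous heat kernel.

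(c). If $x_n\in K_n$ converge to $x$, then $(X^{(n)}_{T_nt})_{t\geq0}$ started at $x_n$ converges in law to $X$ started at $x$, in the Skorokhod space $D([0,\infty),\RR^2)$.
\end{theorem}

Our starting point is the building brick idea of Cao and Qiu (\cite{CQ1} and \cite[Section 8]{CQ2}). Functions with linear boundary values can be glued across cells that no symmetry relates. What matters is that their energy is comparable to the face-to-face conductance. In \cite{CQ2}, the face-to-face estimate is proved first, by folding a wall of many cells onto one cell, and the bricks are built from it. We have no folding map, so we reverse the order. The proof has three steps.

In the first step (Sections \ref{sec2} and \ref{sec3}), we normalize by the mean energy of a brick. We show that in a large array of independent cells, the face-to-face conductance is at least an \textit{absolute} constant times this energy. If it were smaller, then a cheap interior and one layer of small bricks would make a large brick that is too cheap.

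In the second step (Section \ref{sec4}), we iterate this estimate through the levels of $F$. Because the constant is absolute, the losses caused by the holes do not accumulate.

In the third step (Sections \ref{sec5} and \ref{sec6}), we pass from crossings of typical rectangles to all pairs of points, including those next to holes. The limit is taken in Section \ref{sec7}, using the theorems of Kigami \cite{Ki1,Ki2} and Croydon \cite{Cr}.

Several other ingredients have precedents. Subadditivity of energies with affine boundary data is basic in homogenization \cite{DM}, and we learned from \cite{AS,AK} to look for scales on which their mean is almost constant. Gluing symmetric copies of a curve family is a device of Bourdon and Kleiner \cite{BK}. The alternative between straight and crooked paths in Lemma \ref{lemma34} is in the spirit of Bollob\'as and Riordan \cite{BR}. Russo--Seymour--Welsh estimates for resistances, in networks driven by the Gaussian free field, appear in \cite{BDG,DW}. Covering a path by good annuli of varying sizes is familiar from random metrics \cite{GM}. The passage from tortuosity to subdiffusivity follows ideas of Kesten \cite{Ke2} and of Aizenman and Burchard \cite{AB}.\vspace{0.2cm}

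Two questions are left open. First, our limits are subsequential, as in \cite{BB1}, and the subsequence may depend on the sample. We do not prove that the limit is unique. Second, for fixed $k$ we do not reach all $p\geq p_c(k)$.\vspace{0.2cm}

We write $|x|$ for the Euclidean norm, $B(x,r)$ for a Euclidean ball and $|S|$ for the area of a set $S$. The letters $c,C$ denote positive constants that may change from line to line. A constant is \textit{absolute} if it depends on no parameter.

\section{Cell graphs and bricks}\label{sec2}
In this section, we fix the language of crossings and bricks. We first relate the clusters to the components of $F$. A \textit{corner} is a point of $\bigcup_nk^{-n}\ZZ^2$. A given point lies in $F_n$ with probability at most $4p^n$, so almost surely $F$ contains no corner.

\begin{lemma}\label{lemma21}
Suppose that $F$ contains no corner, and let $K$ be a component of $F$. The surviving level-$n$ squares in $\square$ whose closures meet $K$ have their centers in a single cluster $K_n$, and $K_n\to K$ in the Hausdorff metric.
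\end{lemma}
\begin{proof}
The closures of these squares cover the connected set $K$, and two of them that share a point of $K$ share a side. This gives the first claim. Let $\hat K_n$ be the union of the closed squares centered in $K_n$. These sets are compact and connected, contain $K$, and decrease with $n$. Their intersection is a connected subset of $F$, so it equals $K$.
\end{proof}

\head{Configurations} Let $1/h\in\mathbb N$, and give $\LL_h=h(\ZZ+\frac12)^2$ its nearest neighbor edges. A \textit{configuration} is a set $\omega\subset\LL_h$ of \textit{open} vertices. An edge or a path is open if all its vertices are. Paths are self-avoiding, and we also view them as polygonal curves. A \textit{dual path} is a path in the lattice $h\ZZ^2$. For a scalar or vector valued function $f$, put
\[\mcD_S(f)=\sum|f(x)-f(x')|^2,\]
where the sum is over the open edges $xx'$ with both ends in $S$. We omit $S$ if it is the plane.

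\head{Rectangles} Rectangles have the form $[x_1,y_1)\times[x_2,y_2)$. An \textit{$L$-rectangle} has both side lengths in $[L,20L]$. An \textit{$\ell$-cell} is a square $\ell(z+\square)$ with $z\in\ZZ^2$. A \textit{domino} is the union of two cells of a grid that share a side.

\head{Random media} A \textit{random medium} is a random configuration with three properties. Its restrictions to the $1$-cells are independent and, up to translation, identically distributed. Its law is invariant under the quarter turn about $0$. Finally, it is an increasing function of independent Bernoulli variables, so that decreasing events are positively correlated by the Harris inequality.

For $0\leq m\leq n$, let $G_{m,n}\subset\LL_{k^{-n}}$ consist of the points $x$ such that $\xi_Q=1$ for all squares $Q\ni x$ with level in $(m,n]$. Then $G_n:=G_{0,n}$ is a random medium, $W_n=G_n\cap\square$, and $k^mG_{m,m+n}$ has the law of $G_n$.

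\subsection{Good rectangles}
A \textit{weight} is a function $\rho\geq0$ on the open edges, and $\|\rho\|$ is its $\ell^2$ norm. For an open path $\gamma$, let $1_\gamma$ be the indicator of its edges. For a dual path $\gamma$, let $1_\gamma$ be the indicator of the open edges that it crosses. Write $\rho(\gamma)=\langle\rho,1_\gamma\rangle$. The \textit{modulus} of a finite family $\Gamma$ of paths is
\[\Mod\Gamma=\inf\{\|\rho\|^2:\rho(\gamma)\geq1,\ \forall\gamma\in\Gamma\}\in[0,\infty].\]
Weights as in the infimum are called \textit{admissible}. Taking maxima of weights shows that the modulus is subadditive. If $\Gamma\neq\emptyset$, the minimax theorem gives
\begin{equation}\label{eqn21}
(\Mod\Gamma)^{-1/2}=\max_{\|\rho\|\leq1}\min_{\gamma\in\Gamma}\rho(\gamma)=\min\big\{\|\eta\|:\eta\in\operatorname{conv}\{1_\gamma:\gamma\in\Gamma\}\big\}.
\end{equation}
The minimizer $\eta_\Gamma$ is the mean of $1_\gamma$ under some probability measure on $\Gamma$, which we call an \textit{optimal law}. By \eqref{eqn21}, the modulus of a fixed family of dual paths is a decreasing function of $\omega$.

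A \textit{horizontal crossing} of a rectangle $S$ is an open path in $S$ from the first to the last column of $S\cap\LL_h$. Vertical crossings are defined likewise. Each horizontal crossing meets each vertical one. So if both kinds exist, they all lie in one component of $\omega\cap S$, the \textit{crossing cluster}.

\begin{definition}\label{def22}
Let $a,v>0$. A rectangle $S$ is \textit{$a$-conducting} if its horizontal crossings and its vertical crossings both form families of modulus at least $a$. It is \textit{$v$-massive} if it has a crossing cluster with at least $vh^{-2}|S|$ vertices. It is \textit{$(a,v)$-good} if it has both properties.
\end{definition}

These notions are unchanged when $S$ and $\omega$ are dilated together.

\head{Nets} Let $\mathcal A$ be a finite family of cells of a rectangular grid, connected through sides. A \textit{net} of $\mathcal A$ is the union of a horizontal and a vertical crossing of each cell, and of a crossing of each domino in $\mathcal A$ in the direction from one of its cells to the other. The latter contains a crossing of both cells, so a net is connected.

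A \textit{ring} is the family of border cells of a $(2i+1)\times(2i+1)$ block, where $i\geq1$. By following the dominoes in cyclic order, we find in any net of a ring a closed walk that winds once around the inner cells. Hence such a net meets every lattice path from an inner cell to the outside of the block. This fact does not require the paths of the net to be open.

\begin{lemma}\label{lemma23}
For each $p_0\in(p_s,1]$ there are $\delta,c\in(0,1)$ and $C<\infty$ with the following property. Let $\omega$ be a random medium in which each $1$-cell and each domino of $1$-cells is $(a,v)$-good with probability at least $1-\delta$. Let $p'\in[p_0,1]$, and form $\omega'$ by emptying each $1$-cell independently with probability $1-p'$. Then, for $L\geq1$, each $L$-rectangle is $(ca,cv)$-good in $\omega'$ with probability at least $1-Ce^{-cL}$.
\end{lemma}
\begin{proof}
We use two standard results. A finite range dependent $\{0,1\}$-valued field dominates Bernoulli percolation of any prescribed density less than $1$, provided its marginals are close enough to $1$ \cite{LSS}. In supercritical site percolation on $\ZZ^2$, a rectangle with sides comparable to $L$ has at least $cL$ disjoint crossings in each direction, with probability at least $1-Ce^{-cL}$ \cite[Theorem 11.1]{Ke1}.

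Call a $1$-cell \textit{black} if it is not emptied, and if it and the four dominoes containing it are good in $\omega$. For small $\delta$, the black cells dominate supercritical site percolation. Let $S$ be an $L$-rectangle, where we may assume $L\geq10$. Let $S'$ be the union of the $1$-cells whose vertical range lies in that of $S$ and whose horizontal range meets that of $S$. With the required probability, $S'$ is crossed horizontally by at least $cL$ disjoint chains of black cells. We may assume that each chain meets the extreme columns of cells only at its ends.

Let $\rho$ be a weight. By \eqref{eqn21}, each black cell or domino $U$ has a crossing in either direction of $\rho$-length at most $a^{-1/2}\|\rho|_U\|$. These crossings form nets of the chains. By the Cauchy--Schwarz inequality, the total $\rho$-length of all these nets is at most $CLa^{-1/2}\|\rho\|$. Each net contains a horizontal crossing of $S$, so some crossing has length at most $Ca^{-1/2}\|\rho\|$. The vertical direction is the same. By \eqref{eqn21}, $S$ is $ca$-conducting.

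After removing its two end cells, a chain lies in $S$ and has at least $L-2$ cells. A net of this shorter chain is joined inside $S$ to the first and last columns of $S\cap\LL_h$, by parts of the crossings of the two end dominoes. So the crossing cluster of $S$ contains the crossing clusters of all these cells. It has at least $cL(L-2)vh^{-2}$ vertices.
\end{proof}

We write $\delta_*,c_*,C_*$ for the absolute constants that Lemma \ref{lemma23} gives for $p_0=1$.

\subsection{Bricks}
Let $Q$ be a square with vertices in $h\ZZ^2$. A point of $Q\cap\LL_h$ is a \textit{border vertex} if it has a lattice neighbor outside $Q$. Let $N_Q$ be the number of lattice edges from an open vertex in $Q$ to a vertex outside $Q$.

\begin{definition}\label{def24}
A \textit{brick} on $Q$ is a map $u:Q\cap\LL_h\to\overline Q$ with $u(x)=x$ at all border vertices. Put
\[e_Q(u)=\mcD_Q(u)+\tfrac12h^2N_Q,\qquad D(Q)=|Q|^{-1}\min\{e_Q(u):u\text{ is a brick on }Q\}.\]
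\end{definition}

The number $D(Q)$ is an increasing function of $\omega\cap Q$, and it is unchanged by dilations.

\begin{lemma}\label{lemma25}
(a). Let squares $Q_i$ partition $Q$, and let $u_i$ be bricks on $Q_i$. Together they form a brick $u$ on $Q$ with $e_Q(u)\leq\sum_ie_{Q_i}(u_i)$. In particular, $|Q|D(Q)\leq\sum_i|Q_i|D(Q_i)$.

(b). $D(Q)\leq2$, with equality if all vertices in $Q$ are open.

(c). If $Q$ has side $\ell\geq2h$ and is $a$-conducting, then $D(Q)\geq a/4$.
\end{lemma}
\begin{proof}
(a). An open edge between $Q_i$ and $Q_j$ has energy $h^2$, and it is counted in both $N_{Q_i}$ and $N_{Q_j}$. (b). If all vertices are open, the identity is harmonic, hence optimal, and its energy is $2|Q|$. (c). The absolute increments of the first coordinate of a brick, divided by $\ell-h$, are admissible for the horizontal crossings.
\end{proof}

For a $1$-cell $Q$, let $V_r(Q)$ be $h^2$ times the number of $x\in Q$ that are joined by an open path to a vertex $y$ with $|x-y|_\infty\geq r$. For a random medium and $\ell\in\mathbb N$, define
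\[d(\ell)=\EE D(\ell\square),\qquad\theta(\ell)=\EE V_\ell(\square).\]
The function $\theta$ is non-increasing, and $d(\ell')\leq d(\ell)$ if $\ell$ divides $\ell'$. Every vertex in a crossing cluster of $3\ell\square$ is joined to distance $\ell$. Together with Lemma \ref{lemma25} (c), this gives, for $\ell\geq 2h$,
\begin{equation}\label{eqn22}
d(\ell)\geq\tfrac a4\,\PP(\ell\square\text{ is $a$-conducting}),\qquad\theta(\ell)\geq v\,\PP(3\ell\square\text{ is $v$-massive}).
\end{equation}

\section{A face-to-face estimate}\label{sec3}
This section is devoted to the following proposition. Its point is that $c_0$ does not depend on $A$.

\begin{proposition}\label{prop31}
There is an absolute constant $c_0\in(0,\frac14]$ such that for each $A\geq1$ there is $A'<\infty$ with the following property. Let a random medium and $a,v>0$ satisfy
\begin{itemize}
\item[(H1)] $\EE D(\square)^2\leq A^2a^2$ and $\EE V_1(\square)^2\leq A^2v^2$;
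\item[(H2)] for $L\geq1$, each $L$-rectangle is $(a,v)$-good with probability at least $1-Ae^{-L/A}$.
\end{itemize}
Then, for each integer $b\geq A'$, each $(b/10)$-rectangle is $(c_0d(b),c_0\theta(b))$-good with probability at least $1-e^{-b/A'}$.
\end{proposition}

We fix such a medium throughout the section. By \eqref{eqn22}, for all $\ell$ larger than a constant depending only on $A$,
\begin{equation}\label{eqn31}
a/8\leq d(\ell)\leq d(1)\leq Aa,\qquad\theta(\ell)\geq v/2.
\end{equation}

\subsection{Dual paths}
For $\ell\in\mathbb N$ and an $\ell$-cell $Q$, let $\Sigma(Q)$ be the family of dual paths that start in $\overline Q$ and end when they first reach $|\cdot|_\infty$-distance $\ell$ from their starting point. Put $U(Q)=\Mod\Sigma(Q)$ and $U_\ell=U(\ell\square)$.

\begin{lemma}\label{lemma32}
Let $\ell\geq2$ and $\tau>0$.

(a). An $\ell$-cell, or a domino of $\ell$-cells, fails to be $(2\tau)^{-1}$-conducting with probability at most $2\PP(U_\ell>\tau)$.

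(b). $\PP(U_\ell>144/a)\leq12Ae^{-\ell/(2A)}$.
\end{lemma}
\begin{proof}
(a). Call the rectangle $S$, and suppose for instance that its horizontal crossings have an admissible weight $\rho$ with $\|\rho\|^2<(2\tau)^{-1}$. Let $f=0$ on the first column. At the other vertices of $S$, let $f$ be the minimum of $1$ and the $\rho$-distance to the first column along open paths in $S$. Then $f=1$ on the last column.

For $t\in(0,1)$, the lattice edges between $\{f<t\}$ and $\{f\geq t\}$ separate these two columns. So some dual path $\sigma_t$ joins the bottom of $\overline S$ to its top and crosses only such edges. If $t$ is uniform, an open edge $e$ is crossed with probability at most $\rho(e)$. By \eqref{eqn21}, the family of the $\sigma_t$ has modulus greater than $2\tau$. Each $\sigma_t$ begins with a path of $\Sigma(Q)$, for one of the at most two $\ell$-cells $Q\subset S$. Hence $U(Q)>\tau$ for one of them.

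(b). Consider the rectangles $[-2\ell,3\ell)\times[i\ell/2,(i+1)\ell/2)$, $-2\leq i\leq3$, and their transposes. Suppose that all twelve are $a$-conducting. Each $\sigma\in\Sigma(\ell\square)$ traverses one of them in the short direction, and so crosses an edge of each of its long crossings. Thus the sum of the twelve vectors $\eta_\Gamma$, with $\Gamma$ the families of long crossings, is admissible for $\Sigma(\ell\square)$. Its norm is at most $12a^{-1/2}$. Now use (H2).
\end{proof}

Given a curve and $\epsilon>0$, mark its starting point, and then successively mark the first point at $|\cdot|_\infty$-distance $\epsilon$ from the last mark. The arcs between consecutive marks are its \textit{$\epsilon$-steps}.

\begin{lemma}\label{lemma33}
There is an absolute integer $m\geq1000$ with the following property. Suppose that the endpoints of a plane curve have $|\cdot|_\infty$-distance $1$, and that it has at most $6m$ steps of size $1/m$. Then it has a subarc, with endpoints $y,z$ such that $|y-z|\geq1/m$, that stays within $|y-z|/100$ of the segment $[y,z]$.
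\end{lemma}
\begin{proof}
Otherwise there are counterexamples $\sigma_m$, starting at $0$, for all large $m$. Parametrize $\sigma_m$ on $[0,7]$ so that each step and the final incomplete arc take time $1/m$, after which the curve is constant. Then $|\sigma_m(t)-\sigma_m(t')|_\infty\leq|t-t'|+3/m$. A subsequence converges uniformly to a non-constant Lipschitz curve. Near a point where its derivative exists and is non-zero, the limit has an arc with distinct endpoints $y,z$ that stays within $|y-z|/200$ of $[y,z]$. For large $m$ in the subsequence, the corresponding arc of $\sigma_m$ gives a contradiction.
\end{proof}

We keep this $m$ until the end of the section. Let $\Capa(r)$ be the minimum of $\mcD(\phi)$ over all $\phi:\LL_h\to[0,1]$ that equal $1$ on $B(0,r/8)$ and vanish outside $B(0,r)$. It is an increasing function of $\omega$.

\begin{lemma}\label{lemma34}
There are absolute constants $c_1\in(0,1)$ and $C_1\geq1$ such that the following holds. Let $s\in\mathbb N$, $\ell=m^2s$ and $\tau,\delta>0$. If $\PP(U_\ell>\tau)\geq\delta$, then either
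\[\PP(U_{\ell/m}>2\tau)\geq c_1\delta,\]
or there is $r\in[8s,5m^2s]$ with
\[\PP\big(\Capa(r)\leq C_1/\tau\big)\geq(c_1\delta)^4.\]
\end{lemma}
\begin{proof}
All paths of $\Sigma(\ell\square)$ lie in $[-\ell,2\ell]^2$. This square is the closure of the union of $9m^2$ cells $Q'$ of side $\ell/m$, and each $(\ell/m)$-step belongs to some $\Sigma(Q')$. Take the maximum of optimal weights for these families and divide it by $6m$. The result is admissible for the paths with more than $6m$ steps. So those paths have modulus at most $\frac14\max_{Q'}U(Q')$.

Next, let $y,z\in s\ZZ^2\cap[-\ell,2\ell]^2$ with $r:=|y-z|\geq ms/2$. Let $\Pi(y,z)$ consist of the dual paths that start within $r/20$ of $y$, end within $r/20$ of $z$, and stay within $r/20$ of $[y,z]$. A path with at most $6m$ steps contains a member of some $\Pi(y,z)$. Indeed, Lemma \ref{lemma33} gives an almost straight subarc whose chord has length at least $ms\geq 1000s$. We extend it to whole edges and round its endpoints to $s\ZZ^2$, with errors at most $2s$. Therefore
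\[U_\ell\leq\tfrac14\max_{Q'}U(Q')+\sum_{y,z}\Mod\Pi(y,z).\]
Let $c_1=\frac12(3m^2+1)^{-4}$. If the first alternative fails, a union bound gives a pair $y,z$ with
\[\PP\big(\Mod\Pi(y,z)>c_1\tau\big)\geq c_1\delta.\]

Use orthonormal coordinates whose first axis is parallel to $z-y$. Translate $\Pi(y,z)$ by a vector of the original lattice $\ZZ^2$, so that the midpoint of $[y,z]$ comes within $1$ of $(0,r/4)$. Since $r\geq500$, each translated path lies in $B(0,r)$ and traverses
\[[-5r/16,5r/16]\times[3r/16,5r/16]\]
in the long direction. Let $\Pi_1,\dots,\Pi_4$ be the images of this family under the four rotations by multiples of $\pi/2$. By the Harris inequality, they all have modulus greater than $c_1\tau$ with probability at least $(c_1\delta)^4$.

On this event, sample one path from each $\Pi_i$ with an optimal law. The union of the four paths separates $B(0,r/8)$ from infinity. Let $\phi(x)$ be the probability that it separates $x$ from infinity. Then $\phi$ is a competitor for $\Capa(r)$, and $|\phi(x)-\phi(x')|\leq\sum_i\eta_{\Pi_i}(xx')$ on open edges. Hence $\mcD(\phi)\leq16/(c_1\tau)$.
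\end{proof}

\subsection{Assembling a brick}
The next lemma turns cut-off functions into a brick. The boundary values are corrected by a thin layer of smaller bricks.

\begin{lemma}\label{lemma35}
There is an absolute constant $C_2\geq1$ such that the following holds. Let $s\geq1$ and $H\geq10$ be integers, and let $r\in[8s,5m^2s]$. If $\PP(\Capa(r)\leq t)\geq q$, then
\[\PP\Big(D(Hs\square)\leq C_2\big(t+d(s)/H\big)\Big)\geq\tfrac12q^{(H+1)^2}.\]
\end{lemma}
\begin{proof}
Let $Q=Hs\square$, and let $\mathcal B$ be the family of $s$-cells in its three outer layers. Then $\#\mathcal B\leq12H$. By the Markov and Harris inequalities, the following events occur together with the stated probability. First,
\[\sum_{Q'\in\mathcal B}D(Q')\leq24Hd(s).\]
Second, for every $z\in s\ZZ^2\cap\overline Q$ there is $\phi_z:\LL_h\to[0,1]$, equal to $1$ on $B(z,r/8)$ and to $0$ outside $B(z,r)$, with $\mcD(\phi_z)\leq t$.

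On $Q$ we have $\Phi:=\sum_z\phi_z\geq1$. The map $w=\Phi^{-1}\sum_zz\phi_z$ takes values in $\overline Q$ and satisfies $|w(x)-x|\leq r$. For neighbors $x,x'\in Q$,
\[\Phi(x)\big(w(x)-w(x')\big)=\sum_z\big(z-w(x')\big)\big(\phi_z(x)-\phi_z(x')\big).\]
The number of non-zero terms is bounded by an absolute constant, and $|z-w(x')|\leq3r$ in each of them. Hence $\mcD_Q(w)\leq Cs^2H^2t$.

Let $u$ be formed from optimal bricks on the $s$-cells of $Q$. Define
\[\chi(y)=\min\big\{1,(\dist(y,\partial Q)/s-1)_+\big\},\qquad g=(1-\chi\circ u)\,u+(\chi\circ u)\,w.\]
Since $u$ maps each $s$-cell into its closure, $g=u$ on the first layer and $g=w$ from the third layer inwards. In particular, $g$ is a brick. As $\chi$ is $(1/s)$-Lipschitz and $|u-w|\leq Cs$, every edge satisfies
\[|g(x)-g(x')|\leq|w(x)-w(x')|+C|u(x)-u(x')|.\]
The last term is needed only for edges inside $\bigcup\mathcal B$. Counting edges as in Lemma \ref{lemma25} (a), we get
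\[e_Q(g)\leq2\mcD_Q(w)+Cs^2\sum_{Q'\in\mathcal B}D(Q')\leq Cs^2H^2\big(t+d(s)/H\big).\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{prop31}}
We treat the volume first.

\begin{lemma}\label{lemma36}
If $\ell$ is larger than a constant depending only on $A$, then each $\ell$-cell and each domino of $\ell$-cells is $(\theta(\ell)/4)$-massive with probability at least $1-\delta_*/2$.
\end{lemma}
\begin{proof}
Call the rectangle $S$, put $w=\lfloor\sqrt\ell\rfloor$, and cut $S$ into a grid of rectangles with sides in $[w,2w]$. By (H2), this grid has a net except with probability $CA\ell e^{-w/A}$. The net lies in the crossing cluster of $S$. Let $x\in S$ be at distance at least $5w$ from $\partial S$, and suppose that an open path joins it to $|\cdot|_\infty$-distance $5w$. This path meets the net of the ring around the grid rectangle of $x$, before leaving $S$. So $x$ belongs to the crossing cluster.

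The crossing cluster thus has at least $h^{-2}\sum_QV_{5w}(Q)$ vertices, where $Q$ runs over the $1$-cells in $S$ at distance at least $5w$ from $\partial S$. For large $\ell$, the sum has mean at least $\frac12|S|\theta(\ell)$. Its terms have range of dependence $Cw$, so its variance is at most $C|S|w^2A^2v^2$ by (H1). By \eqref{eqn31} and the Chebyshev inequality, it is less than $\frac14|S|\theta(\ell)$ with probability at most $CA^2/\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop31}]
Let $H\geq4C_2$ be a fixed power of $m$, and put $C_3=4C_1C_2$. Both are absolute. Choose $I\in\mathbb N$ with $2^I\geq144A$, and put
\[\epsilon=c_1^I\delta_*/4,\qquad q=\tfrac12\epsilon^{4(H+1)^2}.\]
Choose $N\in\mathbb N$ with $2^{10}A^2m^{-2N}\leq q/4$, and put $\Lambda=Hm^{I+2+N}$. Finally, let $\ell_1$ be a power of $m$ so large that \eqref{eqn31}, Lemma \ref{lemma36} and the bound $\PP(U_\ell>144/a)<\epsilon$ hold for all $\ell\geq\ell_1$. These choices depend only on $A$.\vspace{0.2cm}

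\noindent\textit{Step 1. Choice of a scale.} The sequence $d(\Lambda^i\ell_1)$, $i\geq0$, is non-increasing and stays in $[a/8,Aa]$. So there is $s_0=\Lambda^i\ell_1$, bounded in terms of $A$, with
\[d(\Lambda s_0)\geq(1-q/16)\bar d,\qquad\text{where }\bar d:=d(s_0).\]
Let $L$ be a power of $m$ in $[m^Ns_0,\Lambda s_0]$, and let $\bar D$ be the average of $D$ over the $s_0$-cells in $L\square$. Then $\bar D-D(L\square)$ is non-negative, and its mean is at most $q\bar d/16$. Also $\EE\bar D=\bar d$, and $\operatorname{Var}\bar D\leq m^{-2N}A^2a^2$ by (H1) and Lemma \ref{lemma25} (a). Therefore
\begin{equation}\label{eqn32}
\PP\big(D(L\square)\leq\bar d/2\big)\leq\PP\big(\bar D-D(L\square)\geq\bar d/4\big)+\PP\big(\bar D\leq3\bar d/4\big)\leq q/2.
\end{equation}

\noindent\textit{Step 2. For $\ell=m^{I+2+N}s_0$ and $\tau=C_3/\bar d$, we have $\PP(U_\ell>\tau)<\delta_*/4$.}

Suppose not, and let $j\in\{0,\dots,I\}$ be the largest integer with
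\[\PP\big(U_{\ell/m^j}>2^j\tau\big)\geq c_1^j\delta_*/4.\]
Since $2^I\tau\geq144/a$, the choice of $\ell_1$ gives $j<I$. Apply Lemma \ref{lemma34} with $s=\ell/m^{j+2}$. The first alternative is excluded by the maximality of $j$. Hence $\PP(\Capa(r)\leq C_1/\tau)\geq\epsilon^4$ for some $r\in[8s,5m^2s]$. By Lemma \ref{lemma35}, with probability at least $q$,
\[D(Hs\square)\leq C_2\big(C_1/\tau+d(s)/H\big)\leq\bar d/2.\]
This contradicts \eqref{eqn32} for $L=Hs$.\vspace{0.2cm}

\noindent\textit{Step 3. Passage to scale $b$.} By Step 2, Lemma \ref{lemma32} (a) and Lemma \ref{lemma36}, each $\ell$-cell and each domino of $\ell$-cells is $(d(\ell)/(2C_3),\theta(\ell)/4)$-good with probability at least $1-\delta_*$. Shrink the medium by the factor $\ell$ and apply Lemma \ref{lemma23} with $p_0=1$. For $b\geq16A\ell$, each $(b/10)$-rectangle is then
\[\big(c_*d(\ell)/(2C_3),\ c_*\theta(\ell)/4\big)\text{-good}\]
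with probability at least $1-C_*e^{-c_*b/(10\ell)}$. We have $\theta(b)\leq\theta(\ell)$. Filling $b\square$ with $\ell$-cells and a remainder of $1$-cells gives
\[d(b)\leq d(\ell)+(2\ell/b)d(1)\leq2d(\ell).\]
As $\ell$ is bounded in terms of $A$, the proposition follows with $c_0=c_*/(4C_3)$.
\end{proof}

\section{The constants $a_n$ and $\pi_n$}\label{sec4}
In this section, we return to fractal percolation. Let $D^{(n)}$ and $V^{(n)}$ be the values of $D(\square)$ and $V_1(\square)$ in the medium $G_n$, and define
\[a_n=\EE D^{(n)}\in(0,2],\qquad\pi_n=\EE V^{(n)}\in(0,1].\]

\head{Choice of parameters} In case (II), set $p_0=1$. Let $b_0\geq100$ be a constant depending only on $p_0$, large enough for the finitely many requirements in the proofs of Proposition \ref{prop41} and Lemma \ref{lemma53}. We will go through the levels $M$ at a time, where $b:=k^M\geq b_0$.

In case (I), take $k_0(p_0)=b_0$ and $M=1$. In case (II), take the least $M$ with $k^M\geq b_0$. Then choose $p_1(k)<1$ so that, for $p\geq p_1(k)$, all squares $Q\subset3\square$ with level in $[1,M]$ have $\xi_Q=1$ with probability at least $1-e^{-b}$.

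\subsection{A uniform crossing estimate}
\begin{proposition}\label{prop41}
There is $\kappa\in(0,1)$ such that $a_{n+M}\geq\kappa a_n$ and $\pi_{n+M}\geq\kappa\pi_n$ for all $n\geq0$, while $a_n\geq1$ and $\pi_n\geq\frac12$ for $n<M$. For all $n\geq M$, each $(1/10)$-rectangle is $(c_0a_n,c_0\pi_n)$-good in $G_n$ with probability at least $1-e^{-\sqrt b}$.
\end{proposition}
\begin{proof}
Let $\delta,c$ be the constants of Lemma \ref{lemma23} for $p_0$. Put $\kappa=cc_0/8$ and $B=4\kappa^{-2}$. We prove the following by induction on $n$.
\begin{itemize}
\item[(i)] $\EE(D^{(n)})^2\leq Ba_n^2$ and $\EE(V^{(n)})^2\leq B\pi_n^2$.
\item[(ii)] Each $1$-cell and each domino of $1$-cells is $(c_0a_n,c_0\pi_n)$-good in $G_n$ with probability at least $1-\delta$.
\end{itemize}

Let $n<M$. With probability at least $1-e^{-b}$, all vertices in a given $3\times3$ block of $1$-cells are open. A fully open cell or domino is $(\frac12,1)$-good. If the block around $\square$ is fully open, then $D^{(n)}=2$ and $V^{(n)}=1$. This gives $a_n\geq1$, $\pi_n\geq\frac12$, (i) and (ii).

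Now assume (i) and (ii) for $n$. The medium $\omega=bG_{M,n+M}$ has the law of $G_n$. In case (I), let $\omega'=bG_{n+1}$, which arises from $\omega$ by emptying $1$-cells with probability $1-p$. In case (II), let $\omega'=\omega$. In both cases $\omega'$ is a random medium and
\[bG_{n+M}\subset\omega'\subset\omega.\]
The first two configurations agree on any given $3\times3$ block of $b$-cells with probability at least $1-e^{-b}$.

By (i), (ii) and Lemma \ref{lemma23}, $\omega'$ satisfies (H1) and (H2) with
\[a=8\kappa a_n,\qquad v=8\kappa\pi_n,\]
and with a constant $A$ that depends only on $p_0$. For large $b_0$, it follows that in $G_{n+M}$ the square $\square$ is $a$-conducting, and $3\square$ is $v$-massive, each with probability at least $\frac12$. By \eqref{eqn22}, $a_{n+M}\geq\kappa a_n$ and $\pi_{n+M}\geq\kappa\pi_n$.

Next, $D^{(n+M)}$ and $V^{(n+M)}$ are at most the averages of $D(Q)$ and $V_1(Q)$ over the $b^2$ unit cells $Q\subset b\square$, computed in $\omega$. In either average, each term is independent of all but $25$ terms. If $b_0^2\geq25B$, we obtain
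\[\EE(D^{(n+M)})^2\leq(1+25Bb^{-2})a_n^2\leq2\kappa^{-2}a_{n+M}^2,\]
and likewise for $V^{(n+M)}$. This is (i) for $n+M$.

Finally, apply Proposition \ref{prop31} to $\omega'$, for which $d(b)\geq a_{n+M}$ and $\theta(b)\geq\pi_{n+M}$. A $(1/10)$-rectangle lies in a $3\times3$ block of $1$-cells. So it fails to be $(c_0a_{n+M},c_0\pi_{n+M})$-good in $G_{n+M}$ with probability at most
\[e^{-b/A'}+e^{-b}\leq e^{-\sqrt b}\leq\delta,\]
if $b_0$ is large. This proves (ii) for $n+M$ and the last assertion. None of the requirements on $b_0$ depends on $n$.
\end{proof}

\subsection{Exponents}
From now on, constants may depend on $k,p$ and $b$.

\begin{proposition}\label{prop42}
For all $m,n\geq0$,
\[a_{n+1}\leq pa_n,\qquad a_{m+n}\leq Ca_ma_n,\qquad\pi_{m+n}\leq\pi_m\pi_n.\]
Consequently, the limits $\zeta=-\lim n^{-1}\log_ka_n$ and $d_W=\lim n^{-1}\log_kT_n$ exist and are finite, and $\zeta\geq\log_k(1/p)$.
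\end{proposition}
\begin{proof}
The first inequality is Lemma \ref{lemma25} (a) for the level-$1$ squares, since $D=0$ on an empty square.

For the second, let $u$ be an optimal brick on $\square$ for $G_m$. Let $Q\subset\square$ be a surviving level-$m$ square, and let $z$ be one of its four corners. If $z\in\partial\square$, put $\Psi_Q(z)=z$. Otherwise, consider the surviving level-$m$ squares with corner $z$, take the component of $Q$ among them under side adjacency, and let $\Psi_Q(z)$ be the average of $u$ over their centers. Extend $\Psi_Q$ bilinearly to $\overline Q$, and let $L_Q$ be its Lipschitz constant.

The maps $\Psi_Q$ agree on common sides, and they equal the identity on sides in $\partial\square$. Compare $\Psi_Q(z)$ with the value of $u$ at the center of $Q$. The difference is bounded by three increments of $u$ around $z$, or by $k^{-m}$ if $z\in\partial\square$. In the latter case $Q$ contributes to $N_\square$. Thus
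\begin{equation}\label{eqn41}
\sum_Qk^{-2m}L_Q^2\leq CD^{(m)}.
\end{equation}

Let $h=k^{-m-n}$, and let $u_Q$ be an optimal brick on $Q$ for $G_{m,m+n}$. Put $g=\Psi_Q\circ u_Q$ on each surviving $Q$, and $g(x)=x$ elsewhere. An open edge between $Q$ and $Q'$ has energy at most $\frac12h^2(L_Q^2+L_{Q'}^2)$. Hence, in $G_{m+n}$,
\[\mcD_\square(g)\leq\sum_QL_Q^2e_Q(u_Q).\]
If $x\in Q$ is a border vertex of $\square$, then $L_Q\geq1$ and $|g(x)-x|\leq L_Qh$. If $x$ is open, it also contributes to $N_Q$. Resetting $g(x)=x$ at these vertices therefore gives a brick with energy at most $C\sum_QL_Q^2e_Q(u_Q)$. The variables $e_Q(u_Q)$ have mean $k^{-2m}a_n$ and are independent of $G_m$. So \eqref{eqn41} yields $a_{m+n}\leq Ca_ma_n$.

For the third inequality, suppose that $x$ is joined to $|\cdot|_\infty$-distance $1$ in $G_{m+n}$. Then the center of its level-$m$ square is joined to distance $1$ in $G_m$, and $x$ is joined to distance $k^{-m}$ in $G_{m,m+n}$. These events are independent, and averaging over $x$ gives the claim.

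The limits exist by Fekete's lemma, and they are finite by Proposition \ref{prop41}.
\end{proof}

\begin{proposition}\label{prop43}
$d_W>2$.
\end{proposition}
\begin{proof}
Let $\mathsf L_n\in[1,\infty]$ be the least Euclidean length of an open path of $G_n$ that starts in $\square$ and reaches $|\cdot|_\infty$-distance $1$ from its starting point. Almost surely $F$ contains no non-constant rectifiable curve \cite{Ch,BJ}. This implies $\mathsf L_n\to\infty$ almost surely. Indeed, a limit of paths of bounded length would be such a curve in the union of the copies of $F$ in the $1$-cells. It would avoid all corners, and hence have a non-constant subarc inside one copy.

Put $\epsilon=64^{-18}$. Fix $m\geq M$ with $\PP(\mathsf L_m<100)\leq\epsilon/2$ and $2k^{2m}2^{-k^m}\leq\epsilon/2$.\vspace{0.2cm}

\noindent\textit{Claim. If $\PP(\mathsf L_n<t)\leq\epsilon$, then $\PP(\mathsf L_{m+n}<2t)\leq\epsilon$.}

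Call a level-$m$ square \textit{fast} if an open path of $G_{m,m+n}$, of length less than $tk^{-m}$, starts in it and reaches distance $k^{-m}$. This has probability at most $\epsilon$, and it depends only on the surrounding $3\times3$ block. At most $16^s$ side-connected families of $s$ squares contain a given square. In a fixed family, at least half of the squares are fast with probability at most $2^s\epsilon^{s/18}$. So, except with probability $\epsilon$, we have $\mathsf L_m\geq100$, and fewer than half of the squares are fast in every side-connected family that meets $\square$ and has at least $k^m$ members.

On this event, a path $\gamma$ competing for $\mathsf L_{m+n}$ visits at least $100k^m$ level-$m$ squares. At least $50k^m$ of them are not fast. In the $3\times3$ block around each of these, $\gamma$ has length at least $tk^{-m}$. Its total length is at least $50t/9\geq2t$, which proves the claim.\vspace{0.2cm}

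Hence $\PP(\mathsf L_n<2^i)\leq\epsilon$ for $n=im$, $i\geq1$. Consider the horizontal crossings of $[0,2)\times[0,1)$ in $G_n$. Each vertex on them is joined to distance $1$. By the Markov inequality, with probability at least $\frac34$ they use at most $16\pi_nk^{2n}$ edges in total. If also $\mathsf L_n\geq2^i$, the weight $2^{-i}k^{-n}$ on these edges is admissible, and the modulus is at most $16\cdot4^{-i}\pi_n$. Comparing with Proposition \ref{prop41} gives $c_0a_n\leq16\cdot4^{-i}\pi_n$. Thus $d_W\geq2+m^{-1}\log_k4$.
\end{proof}

\section{Barriers}\label{sec5}
In this section, we show that every vertex is enclosed, at many scales, by a connected subgraph that conducts well. Next to a hole, this subgraph is an arc rather than a circuit. We fix $n$ and put $J=\lfloor n/M\rfloor$.

\head{Tiles} For $0\leq j\leq J$, let $s_j=b^{-j}/9$. A \textit{$j$-tile}, or tile of generation $j$, is an $s_j$-cell. For $j<J$, it has $b^2$ \textit{children} of generation $j+1$. We write $z_T$ for the center of a tile $T$, and $T^+$ for the $9\times9$ block of tiles centered at $T$. The \textit{two rings of $T$} consist of the border tiles of the $5\times5$ and $9\times9$ blocks centered at $T$.

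\begin{definition}\label{def51}
Let $T$ be a $j$-tile with $j<J$. A ring of $T$ is \textit{sound} if all its tiles and dominoes are $(c_0a_{n-jM},c_0\pi_{n-jM})$-good in $G_{jM,n}$. The tile $T$ is \textit{shielded} if at least one of its two rings is sound, and \textit{exposed} otherwise.
\end{definition}

A ring has at most $32$ tiles and $32$ dominoes. By Proposition \ref{prop41} and scaling, it fails to be sound with probability at most $\epsilon_b:=64e^{-\sqrt b}$.

\begin{lemma}\label{lemma52}
Let $\mathcal S$ be a finite set of tiles of generations less than $J$. All of them are exposed with probability at most $\epsilon_b^{\#\mathcal S/1800}$.
\end{lemma}
\begin{proof}
In each generation, sort the tiles by their two indices modulo $30$, and keep a largest class. This gives $\mathcal S'\subset\mathcal S$ with $\#\mathcal S'\geq\#\mathcal S/900$, in which distinct $j$-tiles have centers at least $30s_j$ apart. All distances in this proof refer to $|\cdot|_\infty$. The soundness of a ring of a $j$-tile $T$ depends only on the variables $\xi_Q$ for squares $Q$ of level greater than $jM$ that meet the ring. These squares lie in the closed ball $B_T$ of radius $9s_j$ about $z_T$.

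For $T'\in\mathcal S'$, consider the tiles $T\in\mathcal S'$ of earlier generations with $|z_T-z_{T'}|_\infty\leq10s_j$, where $j$ is the generation of $T$. If there are any, let $T'$ \textit{point to} the one with the largest $j$, which is unique. Each tile points to at most one other. So at least half of the tiles in $\mathcal S'$ are pointed to at most once. Let $T$ be such a tile, of generation $j$.

Suppose that $T'\in\mathcal S'$ has a later generation and that $B_{T'}$ meets a ring of $T$. Follow the pointers from $T'$. As long as the generation exceeds $j$, the center moves by at most $10\sum_{i>j}s_i\leq20s_{j+1}$ in total, and so stays within $5s_j$ of $z_T$. The chain of pointers must therefore arrive at $T$, through the unique tile $T''$ that points to $T$. Hence $B_{T'}$ lies within $29s_{j+1}$ of $z_{T''}$.

The two rings of $T$ are $s_j>58s_{j+1}$ apart. So one of them is disjoint from $B_{T'}$ for every $T'\in\mathcal S'$ of later generation, and we select this ring. The selected rings depend on disjoint sets of variables, and there are at least $\#\mathcal S/1800$ of them.
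\end{proof}

For a tile $T$, let $\mcT(T)$ be the set of tiles $T'\subset T$ such that all tiles $T''$ with $T'\subset T''\subset T$ are exposed. Tiles of generation $J$ are never exposed. Define
\[Y_n=\max\big\{(\#\mcT(T)-j)_+:\ 0\leq j\leq J,\ T\subset\square\text{ a $j$-tile}\big\}.\]

\begin{lemma}\label{lemma53}
(a). $\sup_n\EE b^{2Y_n}<\infty$.

(b). If $2j+Y_n<J$, then each $x\in\square$ lies in a shielded $i$-tile for some $i\in[j,2j+Y_n]$.
\end{lemma}
\begin{proof}
(a). A $b^2$-ary tree has at most $(eb^2)^s$ subtrees with $s$ vertices that contain the root. For large $b_0$, we have $eb^2\epsilon_b^{1/1800}\leq b^{-3}$. Lemma \ref{lemma52} then gives $\PP(\#\mcT(T)\geq s)\leq b^{-3s}$. Thus, for $s\geq1$,
\[\PP(Y_n\geq s)\leq\sum_{j\geq0}81b^{2j}b^{-3(s+j)}\leq162b^{-3s}.\]

(b). Otherwise the $j$-tile $T$ containing $x$ would satisfy $\#\mcT(T)\geq j+Y_n+1$.
\end{proof}

For a $j$-tile $T$ with $j<J$, let $N(T)$ be the set of vertices of $W_n$ in the $3\times3$ block around $T$ whose level-$jM$ square equals, or shares a side with, the one containing $T$. If an edge of $W_n$ has an end in $T$, then both its ends are in $N(T)$.

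\begin{lemma}\label{lemma54}
Let $T$ be a shielded $j$-tile that meets $W_n$, and let $\rho$ be a weight on $W_n$. There is a connected subgraph $\beta$ of $W_n\cap T^+$ with the following properties.

(a). Each path in $W_n$ from $N(T)$ to the complement of $T^+$ meets $\beta$ before it leaves $T^+$.

(b). $\sum_{e\in\beta}\rho(e)\leq96(c_0a_{n-jM})^{-1/2}\|\rho\|$.

(c). The component of $W_n\cap T^+$ that contains $\beta$ has at least $c_0\pi_{n-jM}s_j^2k^{2n}$ vertices.
\end{lemma}
\begin{proof}
Fix a sound ring, and let $S\subset T^+$ be the block that it borders. The side of $S$ is at most $b^{-j}$. So the level-$jM$ grid cuts $S$ into one, two or four rectangular pieces, each a union of tiles. Call a piece \textit{present} if its level-$jM$ square survives and lies in $\square$. On present pieces $W_n$ coincides with $G_{jM,n}$, and the other pieces do not meet $W_n$.

Let $P$ be the union of the present pieces that can be reached from the piece of $T$ through common sides of present pieces. Then $N(T)\subset P$, and a path of $W_n$ that starts in $P$ stays in $P$ until it leaves $S$. Each piece meets the ring in a non-empty arc of tiles, and pieces with a common side have adjacent arcs. Hence the ring tiles in $P$ form a non-empty side-connected family $\mathcal A$.

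By \eqref{eqn21}, $\mathcal A$ has a net $\beta$ made of at most $96$ crossings, each of $\rho$-length at most $(c_0a_{n-jM})^{-1/2}\|\rho\|$. This gives (b). As $\beta$ meets the crossing cluster of a tile of $\mathcal A$, we also get (c).

To prove (a), extend $\beta$ to a net of the whole ring by lattice paths that need not be open. For a domino with exactly one tile in $\mathcal A$, take the chosen crossing of that tile in the direction of the domino, and continue it straight through the other tile. For tiles and dominoes outside $\mathcal A$, take any lattice crossings. All new vertices lie outside $P$. A path as in (a) meets the extended net before leaving $S$, and it does so in $P$. So it meets $\beta$.
\end{proof}

\section{Resistance and volume estimates}\label{sec6}
In this section, we prove Theorem \ref{thm1}. The barriers give the upper bound for resistance and the lower bound for volume. The opposite bounds come from first moments.

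\begin{lemma}\label{lemma61}
For $\alpha\in(0,\zeta)$ there is $C$, independent of $n$, such that
\[a_nR_n(x,y)\leq C(Y_n+1)^2\Delta_n(x,y)^\alpha\]
whenever $x,y$ lie in the same cluster of $W_n$.
\end{lemma}
\begin{proof}
Let $x\neq y$, and let $\gamma$ be a path between them with diameter $\Delta_n(x,y)\in(b^{-j-1},b^{-j}]$. Then $0\leq j\leq J$. Let $f$ be the function on their cluster that satisfies $f(x)=0$ and $f(y)=1$, and is harmonic elsewhere. Let $\rho$ be its absolute increment on the edges of the cluster, and $0$ on other edges. Thus $\|\rho\|^2=R_n(x,y)^{-1}$.

Call a tile $T$ \textit{near} if $T^+$ contains $x$ or $y$. Each generation has at most $162$ near tiles. Start with the at most $100$ tiles of generation $j$ that contain a vertex of $\gamma$. Whenever a tile of generation less than $J$ is near or exposed, replace it by those of its children that contain a vertex of $\gamma$. Let $\mathcal U$ be the final family.

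A replaced tile that is not near belongs to $\mcT(T_0)$, where $T_0$ is an initial tile or a child of a near tile. So at most $162+(100+162b^2i)(Y_n+i)$ tiles of generation $i$ are replaced. Consequently,
\begin{equation}\label{eqn61}
\#\{\text{$i$-tiles in }\mathcal U\}\leq C(i+1)^2(Y_n+1).
\end{equation}

To each edge $zz'$ of $\gamma$, associate the interval between $f(z)$ and $f(z')$. These intervals cover $[0,1]$. We claim that, for an $i$-tile $T\in\mathcal U$, the intervals of the edges with an end in $T$ cover a set of length at most $Ca_{n-iM}^{-1/2}\|\rho\|$.

If $i=J$, there are at most $4b^2$ such edges, and $a_{n-JM}\leq2$, so the claim holds. If $i<J$, then $T$ is shielded and $x,y\notin T^+$. Take $\beta$ from Lemma \ref{lemma54}. It meets $\gamma$, so it lies in the cluster. Let $z$ be an end of one of our edges, with $z\notin\beta$. By Lemma \ref{lemma54} (a), the component of $z$ in the cluster with $\beta$ removed lies in $T^+$. So $f$ is harmonic on it, and the maximum principle gives $\min_\beta f\leq f(z)\leq\max_\beta f$. Since $\beta$ is connected, $\max_\beta f-\min_\beta f\leq\sum_{e\in\beta}\rho(e)$. The claim follows from Lemma \ref{lemma54} (b).

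Summing over $\mathcal U$ and using \eqref{eqn61}, we find
\[\big(a_nR_n(x,y)\big)^{1/2}\leq C(Y_n+1)\sum_{i=j}^J(i+1)^2\Big(\frac{a_n}{a_{n-iM}}\Big)^{1/2}.\]
Fix $\alpha'\in(\alpha,\zeta)$. By Proposition \ref{prop42}, $a_n/a_{n-iM}\leq Ca_{iM}\leq Cb^{-\alpha'i}$. So the sum is at most $Cb^{-\alpha j/2}$.
\end{proof}

\begin{lemma}\label{lemma62}
There is $c>0$, independent of $n$, such that for $r\in(0,1]$ and $x\in W_n(r)$,
\[\mu_n\big(\{y:\Delta_n(x,y)\leq r\}\big)\geq cb^{-2Y_n}r^4.\]
\end{lemma}
\begin{proof}
Let $j\geq0$ be the least integer with $b^{-j}\leq r$, and put $j'=2j+Y_n$. It suffices to find mass $cb^{-2j'}$. If $j'\geq J$, then $\mu_n(\{x\})\geq k^{-2n}\geq b^{-2(j'+1)}$.

Otherwise, by Lemma \ref{lemma53} (b), $x$ lies in a shielded $i$-tile $T$ with $j\leq i\leq j'$. The set $W_n\cap T^+$ has diameter less than $r$, so the cluster of $x$ leaves $T^+$. By Lemma \ref{lemma54} (a) and (c), the component of $x$ in $W_n\cap T^+$ has mass at least $c_0s_i^2\pi_{n-iM}/\pi_n$. This is enough, since $\pi_{n-iM}\geq\pi_n$ by Proposition \ref{prop42}.
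\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The statements about exponents are Propositions \ref{prop42} and \ref{prop43}.

For $j\leq J$, let $u_j$ be formed from optimal bricks for $G_{jM,n}$ on the level-$jM$ squares in $\square$. Let $v_j$ be the fraction of the vertices in $\square$ that are joined to $|\cdot|_\infty$-distance $b^{-j}$ in $G_{jM,n}$. For $j>J$, let $u_j$ be the identity and $v_j=1$. With energies computed in $W_n$, put
\[E_j=\mcD_\square(u_j)/a_n+v_j/\pi_n.\]
For $j\leq J$, Lemma \ref{lemma25} (a) and scaling give $\EE E_j\leq a_{n-jM}/a_n+\pi_{n-jM}/\pi_n$. For $j>J$, we have $E_j\leq2/a_n+1/\pi_n$. By Proposition \ref{prop41}, $\EE E_j\leq4\kappa^{-j}$ in both cases. So
\[Z_n'=\sum_{j\geq0}(\kappa/2)^jE_j\]
has mean at most $8$.

Let $x\neq y$, and let $j$ be the least integer with $3b^{-j}\leq|x-y|_\infty$. The map $u_j$ moves each point by at most $b^{-j}$ in the maximum norm. So one of its coordinates differs by at least $b^{-j}$ between $x$ and $y$, and
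\[a_nR_n(x,y)\geq b^{-2j}/E_j\geq\big(\kappa/(2b^2)\big)^j/Z_n'.\]
Next, let $j$ be the least integer with $2b^{-j}\leq r$. Every vertex of $W_n(r)$ is joined to distance $b^{-j}$, so
\[\mu_n(W_n(r))\leq4E_j\leq4(2/\kappa)^jZ_n'.\]
Together with Lemmas \ref{lemma53}, \ref{lemma61} and \ref{lemma62}, this proves the theorem with $\lambda=\log_b(2b^2/\kappa)$ and
\begin{equation}\label{eqn62}
Z_n=C(b^{2Y_n}+Z_n')
\end{equation}
for a large constant $C$.
\end{proof}

\section{A limit form}\label{sec7}
In this last section, we prove Theorem \ref{thm2}. A metric is a \textit{resistance metric} if its restriction to each finite set is the effective resistance of a network on that set. We need two known results.

\head{Fact 1} Let $(K,R)$ be a compact resistance metric space, and let $\mu$ be a finite Borel measure with full support. Then $R$ is the resistance metric of a unique resistance form $(\mcE,\mcF)$ \cite[Section 2.3]{Ki1}. This is a conservative regular Dirichlet form on $L^2(K,\mu)$, and its Hunt process has a jointly continuous heat kernel \cite[Theorems 9.4 and 10.4]{Ki2}. The mean commute time between $x$ and $y$ is $R(x,y)\mu(K)$ \cite[Section 2.1]{Cr}.

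\head{Fact 2} Consider a sequence of spaces as in Fact 1 and one further such space, each with a starting point and a continuous map into $\RR^2$. Denote the maps by $\varphi_n$ and $\varphi$. Suppose that the spaces embed isometrically in one metric space so that they converge in the Hausdorff metric, the measures converge weakly, and the starting points converge. Suppose also that $\varphi_n(y_n)\to\varphi(y)$ whenever $y_n\to y$. Then the images of the Hunt processes converge in law in $D([0,\infty),\RR^2)$ \cite[Theorems 1.2 and 7.1]{Cr}.\vspace{0.2cm}

By Fatou's lemma, $\liminf_{n\in\mathcal N}Z_n<\infty$ almost surely. Fix a sample for which this holds and $F$ contains no corner. From now on, $n$ runs through a sequence in $\mathcal N$ along which $Z_n\leq Z<\infty$. By \eqref{eqn62}, $Y_n$ is bounded along it, say by $Y$. The rest of the argument is deterministic, and it applies to every such sequence.

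\begin{lemma}\label{lemma71}
Let $K$ be a non-trivial component of $F$. Then
\[\lim_{\epsilon\to0}\limsup_n\ \max\big\{\Delta_n(x,y):x,y\in K_n,\ |x-y|\leq\epsilon\big\}=0.\]
\end{lemma}
\begin{proof}
By compactness, it suffices to show that $\Delta_n(x_n,y_n)\to0$ if $x_n,y_n\in K_n$ converge to the same point $z\in K$ along a subsequence. Fix $j$ with $b^{-j}<\frac12\diam K$. For large $n$, Lemma \ref{lemma53} (b) gives a shielded $i$-tile $T\ni x_n$ with $j\leq i\leq2j+Y$.

Only finitely many values of $i$ occur. So for large $n$ we have $|x_n-y_n|_\infty<s_i$, and the closures of the level-$iM$ squares of $x_n$ and $y_n$ both contain $z$. Since $z$ is not a corner, these squares coincide or share a side. Thus $x_n,y_n\in N(T)$. The cluster $K_n$ leaves $T^+$, so by Lemma \ref{lemma54} both points are joined to $\beta$ inside $T^+$. Hence $\Delta_n(x_n,y_n)\leq b^{-j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
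By Theorem \ref{thm1} (b), $W_n$ has at most $Z^2r^{-\lambda-4}$ clusters of diameter at least $r$. By Lemma \ref{lemma21}, distinct components of $F$ have distinct clusters for large $n$. So $F$ has only countably many non-trivial components. By a diagonal argument, it is enough to treat one of them, $K$.\vspace{0.2cm}

\noindent\textit{Step 1. The metric and the measure.} Let $\iota_n:K\to K_n$ be a nearest point map. By Theorem \ref{thm1} (a), Lemma \ref{lemma71} and the triangle inequality, the functions $a_nR_n(\iota_nx,\iota_ny)$ on $K\times K$ are uniformly bounded and asymptotically equicontinuous. Along a subsequence, they converge uniformly to a continuous pseudometric $R$. Lemma \ref{lemma71} then gives $a_nR_n(x_n,y_n)\to R(x,y)$ whenever $x_n\to x$ and $y_n\to y$. Moreover, $R(x,y)\geq Z^{-1}|x-y|_\infty^\lambda$. So $R$ is a metric that induces the Euclidean topology.

By Theorem \ref{thm1} (b), the masses $\mu_n(K_n)$ are bounded. Along a further subsequence, $\mu_n|_{K_n}$ converges weakly to a finite measure $\mu$ on $K$. The lower bound in Theorem \ref{thm1} (b) shows that $\mu$ charges every ball centered in $K$.\vspace{0.2cm}

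\noindent\textit{Step 2. $R$ is a resistance metric.} Let $S\subset K$ be finite. For large $n$, $\iota_n$ is injective on $S$. The trace of $a_n^{-1}\mcD_{K_n}$ on $\iota_nS$ is then the energy $\mcE_n^S$ of a network on $S$, with effective resistances $a_nR_n(\iota_nx,\iota_ny)$. Each conductance is at most the reciprocal of the corresponding effective resistance, so the conductances are bounded. Let $\mcE^S$ be the energy of a limit network. For distinct $x,y\in S$, the inequality
\[|f(x)-f(y)|^2\leq a_nR_n(\iota_nx,\iota_ny)\,\mcE_n^S(f),\quad\forall f:S\to\RR,\]
passes to the limit. Equality holds for some $f_n:S\to[0,1]$ with $f_n(x)=0$ and $f_n(y)=1$. It therefore holds in the limit for any limit point of the $f_n$. So $R|_{S\times S}$ is the effective resistance of $\mcE^S$. Fact 1 now gives (a), and all of (b) except strong locality and continuity of the paths.\vspace{0.2cm}

\noindent\textit{Step 3. Convergence of the walks.} The process of $(K_n,a_nR_n,\mu_n)$ has generator
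\[f\mapsto\frac{1}{a_n\mu_n(\{x\})}\sum_{y\sim x}\big(f(y)-f(x)\big)=\frac{T_n}{\deg(x)}\sum_{y\sim x}\big(f(y)-f(x)\big),\]
so it is $(X^{(n)}_{T_nt})_{t\geq0}$. Let $\mathcal C_n\subset K_n\times K$ consist of the pairs whose Euclidean distance is at most the Hausdorff distance between $K_n$ and $K$. By Step 1, the distortion $\delta_n$ of this correspondence, for the metrics $a_nR_n$ and $R$, tends to $0$. Attach each $K_n$ to $K$ by giving $x'\in K_n$ and $x\in K$ the distance
\[\inf_{(y',y)\in\mathcal C_n}\big\{a_nR_n(x',y')+\delta_n+2^{-n}+R(y,x)\big\},\]
and measure distances between different $K_n$ through $K$. All the spaces embed isometrically in the result.

In this space, points $x_n\in K_n$ converge to $x\in K$ if and only if they do so in the plane. Euclidean nearest point maps $K_n\to K$ move points by $o(1)$ in both metrics. Hence $K_n\to K$ and $\mu_n|_{K_n}\to\mu$ there as well. Fact 2, applied to the inclusions into $\RR^2$, gives (c).

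Finally, the jumps of $X^{(n)}$ have size $k^{-n}$. So $X$ has continuous paths from every starting point. As it is conservative, its Dirichlet form is strongly local \cite[Theorem 4.5.3]{FOT}.
\end{proof}

\end{document}
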